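\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\TR}{\operatorname{TR}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ac}{\mathrm{ac}}
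\newcommand{\cred}{C^*_{\mathrm{red}}}

\title{Absolutely Continuous Spectrum on Products of Trees\\ via Strong Convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the absolutely continuous spectrum of any periodic Jacobi matrix on a Cartesian product of universal covering trees is its whole spectrum, apart from finitely many isolated eigenvalues. The coefficients need not respect the product structure. The same holds for all finite range self-adjoint periodic operators on groups built from $\Z$ by free and direct products. In fact, Sunada's gap labelling remains valid on every interval that carries no absolutely continuous spectrum.

Green functions in this setting need not be algebraic. In place of algebraicity we use a comparison principle. On an interval without absolutely continuous spectrum, a free product can be exchanged for a direct product twisted by large random matrices, and the integrated density of states does not change at all.
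\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a countable group with left regular representation $\lambda$. A \emph{periodic operator of period $n$} on $\Gamma$ is a self-adjoint element
$$H=\sum_{g\in\Gamma}H_g\otimes g\in M_n(\C\Gamma),$$
acting on $\C^n\otimes\ell^2(\Gamma)$ through $\lambda$. Only finitely many $H_g\in M_n(\C)$ are nonzero. If $\Gamma$ acts freely on the vertices of a locally finite graph with $n$ orbits, then every invariant Jacobi matrix on the graph has this form. The \emph{density of states} $\mu_H$ and the \emph{integrated density of states} $N_H$ are given by
$$\int x^p\,d\mu_H(x)=\frac1n\Tr\,(H^p)_e,\qquad N_H(E)=\mu_H\big((-\infty,E]\big).$$
The measure $\mu_H$ has the same null sets as the projection-valued spectral measure of $H$. Thus the spectrum $\Spec(H)$ is the support of $\mu_H$, and the absolutely continuous spectrum $\Spec_{\ac}(H)$ is the support of the absolutely continuous part $\mu_H^{\ac}$.

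One expects the bands of a periodic medium to conduct, that is, to consist of absolutely continuous spectrum. For $\Z^d$ this follows from Floquet theory. For trees it follows from the algebraicity of the Green functions \cite{Aom,ABS}. Garza-Vargas and Kulkarni \cite{GK} placed the theory for trees in the framework of free probability and proposed to carry it to graph products. We address the following two families, to which neither method applies.

\paragraph{Products of Trees.} Let $\cG_1,\dots,\cG_k$ be finite connected graphs without half-loops, and let $\cT_1,\dots,\cT_k$ be their universal covers. Edge weights and a vertex potential on the Cartesian product $\cG_1\,\Box\cdots\Box\,\cG_k$ lift to a Jacobi matrix on $\cT_1\,\Box\cdots\Box\,\cT_k$. This is a periodic operator on a direct product of free groups. If it is a sum of operators on the factors, its density of states is a classical convolution. A general potential destroys this decomposition.

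\paragraph{Iterated Free and Direct Products.} Let $\cP$ be the smallest class of groups that contains $\Z$ and the trivial group and is closed under direct and free products. Examples are $\F_2\times\F_2$ and $(\Z^2*\Z)\times(\Z*(\F_2\times\F_3))$. These are the right-angled Artin groups of graphs with no induced path on four vertices. In probabilistic terms, they describe arbitrary nestings of classical and free independence.

\subsection{Results}

\paragraph{The Absolutely Continuous Spectrum.} Our main result is that absolutely continuous spectrum is present in every subinterval of every band.

\begin{theorem}[The bands are absolutely continuous spectrum]\label{thm:main}
Suppose that $\Gamma$ has a subgroup of finite index $\iota$ that embeds in a member of $\cP$. Let $H$ be a periodic operator of period $n$ on $\Gamma$. Then $\Spec(H)$ has at most $\iota n$ connected components, and $\Spec_{\ac}(H)$ is the union of those components that are not points.
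\end{theorem}

\begin{corollary}[Products of trees]\label{cor:trees}
For any real edge weights and vertex potential on $\cG_1\,\Box\cdots\Box\,\cG_k$, the spectrum of the lifted Jacobi matrix on $\cT_1\,\Box\cdots\Box\,\cT_k$ is the union of its absolutely continuous spectrum and finitely many isolated eigenvalues.
\end{corollary}

\begin{corollary}[Cayley graphs]\label{cor:cayley}
Let $\Gamma$ be a subgroup of a member of $\cP$, and let $H\in\C\Gamma$ be self-adjoint and not a scalar. Then $\Spec(H)=\Spec_{\ac}(H)$ is an interval of positive length. This applies to the adjacency operator for every finite symmetric generating set of a nontrivial such $\Gamma$.
\end{corollary}

To our knowledge, even the existence of absolutely continuous spectrum was not known for a general Cayley graph of $\F_2\times\F_2$.

\begin{remark}[What is not proved]
Theorem \ref{thm:main} excludes intervals of dense pure point spectrum and intervals of purely singular continuous spectrum. It does not exclude singular continuous spectrum embedded in the absolutely continuous spectrum. In this respect it falls short of what is known for a single tree; see Section \ref{sec:future}.
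\end{remark}

\paragraph{Gap Labelling without a Gap.} Sunada's theorem \cite{Sun} says that, on a tree, $nN_H$ is an integer in every spectral gap. We deduce Theorem \ref{thm:main} from the following statement, in which no gap is assumed.

\begin{theorem}[Extended gap labelling]\label{thm:label}
Let $\Gamma\in\cP$ and let $H$ be a periodic operator of period $n$ on $\Gamma$. If $I$ is an open interval with $\mu_H^{\ac}(I)=0$, then $nN_H(E)\in\Z$ for every $E\in I$.
\end{theorem}

\paragraph{Exchanging Free and Classical Independence.} We prove Theorem \ref{thm:label} by removing the free products from $\Gamma$ one at a time. Given finitely generated groups $B,\Lambda_1,\Lambda_2$, put
\begin{equation}\label{eq:groups}
F=\Lambda_1*\Lambda_2,\qquad \Gamma=B\times F,\qquad \Gamma'=B\times\Lambda_1\times\Lambda_2,
\end{equation}
and let $q:\Gamma\to\Gamma'$ be the quotient map. We regard representations of $F$ as representations of $\Gamma$. The terms in the next statement are recalled in Section \ref{sec:prelim}.

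\begin{theorem}[Exact comparison]\label{thm:compare}
Assume that $\Gamma'$ is exact and has rapid decay. Let $\rho_k:F\to\mathcal U(d_k)$ converge strongly to the regular representation. For a periodic operator $H$ of period $n$ on $\Gamma$, define
$$H^{(k)}=\sum_{g\in\Gamma}H_g\otimes\rho_k(g)\otimes q(g)\in M_{nd_k}(\C\Gamma').$$
Let $I$ be an open interval with $\mu_H^{\ac}(I)=0$, and let $J\subset I$ be compact. Then, for all sufficiently large $k$,
$$N_{H^{(k)}}(E)=N_H(E)\qquad\forall E\in J.$$
\end{theorem}

Weak convergence of $\mu_{H^{(k)}}$ to $\mu_H$ is immediate, but spectral type does not pass to weak limits. What we need is equality for a finite $k$. The proof has three parts.

\begin{enumerate}[(1)]
\item The Cauchy transform of $N_{H^{(k)}}-N_H$ has an expansion at infinity, with one term for each nontrivial conjugacy class in $\ker q$. Each term is holomorphic off $\Spec_{\ac}(H)$, whatever singular spectrum $H$ may have.
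\item We group the terms by translation length in the Bass--Serre tree of $F$. The resulting sums are the Taylor coefficients of the logarithm of a perturbation determinant. By strong convergence they decay exponentially outside a thin neighborhood of $\R$.
\item The maximum principle carries this decay across $I$. The whole series is therefore holomorphic there, and Stieltjes inversion gives the equality.
\end{enumerate}

\subsection{Structure of the Paper}

Section \ref{sec:related} discusses earlier work and the origin of our tools. Section \ref{sec:prelim} collects the results that we quote. Parts (1), (2) and (3) are developed in Sections \ref{sec:classes}, \ref{sec:det} and \ref{sec:compare}. Theorems \ref{thm:label} and \ref{thm:main} are deduced in Section \ref{sec:bands}, which can be read directly after Section \ref{sec:prelim}. Section \ref{sec:future} lists open problems.

\subsection{Definitions and Conventions}\label{sec:conv}

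We write $a_g$ for the Fourier coefficients of a matrix $a$ over $\cred(\Gamma)$, and $\|a\|_1=\sum_g\|a_g\|$. For a conjugacy class $c$ we put
$$\tau_c(a)=\sum_{g\in c}\Tr a_g,$$
where $\Tr$ is unnormalized. This is a trace on matrices over $\ell^1(\Gamma)$.

In Sections \ref{sec:classes}--\ref{sec:compare} we work under the hypotheses of Theorem \ref{thm:compare}. After rescaling, $\|\lambda(H)\|\le1$. On the connected open set $\cD=\C\setminus[-1,1]$ let
$$\gamma(z)=\log\big|z+\sqrt{z^2-1}\big|>0$$
be the Green function with pole at infinity. The Chebyshev polynomials $\mathsf C_p$ are bounded by $1$ on $[-1,1]$ and satisfy $|\mathsf C_p(z)|^{1/p}\to e^{\gamma(z)}$ on $\cD$.

\section{Motivation and Related Work}\label{sec:related}

\subsection{Spectral Type on Groups}

Aomoto \cite{Aom} found algebraic equations for the Green functions on universal covers. Avni, Breuer and Simon \cite{ABS} used algebraicity to exclude singular continuous spectrum there. In \cite{GK}, Aomoto's equations and Sunada's theorem are derived from free probability, and the former are placed in a correspondence between graph products and notions of independence. Mixing the free product with the Cartesian product leaves the algebraic world: Garrabrant and Pak \cite{GP} found random walks on a product of two free groups whose Green functions are not even D-finite.

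Bordenave \cite{Bor} reviews what is known about the spectral type of general elements of group algebras. It is understood for virtually free and virtually abelian groups, and he points to a lack of methods for establishing absolutely continuous spectrum beyond them. He proves logarithmic regularity under a condition on the generating set. Bordenave, Letrouit and Sabri \cite{BLS} treat certain product groups for which the spectral measure is a convolution. For right-angled Artin groups, the strong Atiyah conjecture \cite{LOS} bounds the number of eigenvalues. Neither regularity of this kind nor control of atoms distinguishes the two types of continuous spectrum.

The part of Theorem \ref{thm:label} in which $I$ is a true gap, and with it the bound on the number of bands, is a known consequence of the $K$-theoretic methods of Pimsner and Voiculescu \cite{PV}. We do not use it. For free groups, Haagerup, Schultz and Thorbj\o rnsen \cite{HST} obtained this integrality from random matrices by counting eigenvalues exactly in the presence of a gap. The way we pass from Theorem \ref{thm:compare} to integrality follows their idea.

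Two examples show the limits of Theorem \ref{thm:main}. A Cayley graph of the lamplighter group has pure point spectrum that fills an interval \cite{GZ}. On $\Z^2\in\cP$, an irrational magnetic flux turns the spectrum of the adjacency operator into a Cantor set of measure zero \cite{AK}. Thus the theorem fails for general groups, and it fails for twisted group algebras.

\subsection{Sources of the Method}

The link between commutators and absolutely continuous spectrum is classical \cite{Put}; see \cite{LSSW} for semifinite von Neumann algebras. The closest precursor of Section \ref{sec:classes} is the work of Charlesworth and Shlyakhtenko \cite{CS}. Building on an argument of Voiculescu, they used trace class commutators to show that polynomials in suitably regular noncommuting variables do not have purely singular laws. That conclusion concerns the whole measure. Ours must be local in the energy and must allow coefficients in $\cred(B)$.

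The representations in Section \ref{sec:det} are those of Pytlik and Szwarc \cite{PS}, extended to general trees by Valette \cite{Val}. Our determinant is a relative of the Ihara--Bass zeta function; see \cite{CMS} for a von Neumann algebraic version. The Banach algebra in which it lives is an unconditional completion in the sense of Lafforgue \cite{Laf}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Rapid Decay and Exactness}

A finitely generated group $\Lambda$ with word length $|\cdot|$ has \emph{rapid decay} if there are $C,\alpha>0$ with
$$\|\lambda(a)\|\le C\Big(\sum_g(1+|g|)^{2\alpha}|a_g|^2\Big)^{1/2}\qquad\forall a\in\C\Lambda.$$
It is \emph{exact} if $\cred(\Lambda)$ is an exact $C^*$-algebra. The group $\Z$ has both properties. Both pass to direct and free products, by \cite{Jol} for rapid decay and by \cite{BO,Dyk} for exactness. Hence every member of $\cP$ has them.

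We also use Fell's absorption principle: the tensor product of $\lambda$ with any unitary representation is a multiple of $\lambda$.

\subsection{Strong Convergence}

Finite-dimensional unitary representations $\rho_k$ of $\Lambda$ \emph{converge strongly} to $\lambda$ if, for every $a\in\C\Lambda$, we have $\|\rho_k(a)\|\to\|\lambda(a)\|$ and the normalized trace of $\rho_k(a)$ tends to $a_e$.

\begin{proposition}[Exact coefficients; see {\cite[\S9]{HT}, \cite[\S2]{vH}}]\label{prop:exact}
If $\rho_k$ converges strongly to $\lambda$ and $\mathcal A$ is an exact $C^*$-algebra, then $\|(\mathrm{id}\otimes\rho_k)(a)\|\to\|(\mathrm{id}\otimes\lambda)(a)\|_{\min}$ for every $a\in\mathcal A\otimes\C\Lambda$.
\end{proposition}

\begin{theorem}[Collins--Male {\cite[Theorem 1.4]{CM}}]\label{thm:CM}
Suppose that $\rho_d:\Lambda\to\mathcal U(d)$, $d\ge1$, converges strongly to $\lambda$. Extend $\rho_d$ to $\Lambda*\Z$ by sending the generator of $\Z$ to a Haar distributed unitary. Almost surely, the extensions converge strongly to the regular representation of $\Lambda*\Z$.
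\end{theorem}

\begin{lemma}[Models in every dimension]\label{lem:models}
Every $\Lambda\in\cP$ has representations $\rho_d:\Lambda\to\mathcal U(d)$, $d\ge1$, that converge strongly to $\lambda$.
\end{lemma}

\begin{proof}
The trivial group is clear, and for $\Z$ we use the regular representation of $\Z/d\Z$. Suppose that $\Lambda_1,\Lambda_2\in\cP$ have such sequences $\rho_d,\rho'_d$.

Fix a finite subset of $\C[\Lambda_1\times\Lambda_2]$. Call a representation $\epsilon$-good if its norms and normalized traces on this set are within $\epsilon$ of those of $\lambda$. By Proposition \ref{prop:exact}, $\rho_a\otimes\lambda$ is $\epsilon/2$-good for all large $a$. For each such $a$, the same proposition shows that $\rho_a\otimes\rho'_b$ is $\epsilon$-good for all large $b$. The pairs $(a,a^i)$ and $(a+1,(a+1)^i)$, with $i$ large, give $\epsilon$-good representations of coprime dimensions. Direct sums of copies of these are $\epsilon$-good and attain every large dimension. A diagonal argument proves the lemma for $\Lambda_1\times\Lambda_2$.

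Theorem \ref{thm:CM} now gives it for $(\Lambda_1\times\Lambda_2)*\langle u\rangle$. Restrict to the subgroup generated by $\Lambda_1$ and $u\Lambda_2u^{-1}$, which is $\Lambda_1*\Lambda_2$.
\end{proof}

\subsection{The Bass--Serre Tree}

The group $F=\Lambda_1*\Lambda_2$ acts on a tree with vertex set $V=F/\Lambda_1\sqcup F/\Lambda_2$, freely on the edges \cite{Ser}. The tree need not be locally finite. We let $\Gamma=B\times F$ act through $F$, fix a root $o\in V$, and write
$$\len(g)=\min_{x\in V}d(x,gx).$$
This depends only on the conjugacy class of $g$. If $h\in F$ has $\len(h)>0$, then $h$ translates a unique line, its axis, by $\len(h)$, and its centralizer in $F$ is infinite cyclic.

The vertex stabilizers in $\Gamma$ are the conjugates of $B\times\Lambda_i$, and $q$ is injective on each of them. Therefore every nontrivial element of $\ker q$ lies in $\{e\}\times F$ and has positive translation length.

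\section{Conjugacy Classes and Absolutely Continuous Spectrum}\label{sec:classes}

For a nontrivial conjugacy class $c\subset\ker q$ and $|z|>\|H\|_1$, define
\begin{equation}\label{eq:fc}
f_c(z)=\tau_c\big(\log(1-H/z)\big)=-\sum_{p\ge1}\frac{\tau_c(H^p)}{p\,z^p}.
\end{equation}
We show that these functions do not see the singular spectrum.

\begin{proposition}\label{prop:class}
The function $f_c$ extends holomorphically to $\C\setminus\Spec_{\ac}(H)$.
\end{proposition}

The proof rests on the following estimate.

\begin{lemma}\label{lem:comm}
Let $\mathcal N$ be a von Neumann algebra with a faithful normal semifinite trace $\TR$. Let $A,X\in\mathcal N$ with $A=A^*$. Suppose that $[A,X]=P[A,X]$ for a projection $P\in\mathcal N$ of finite trace. Then the complex measure
$$\nu(S)=\TR\big(1_S(A)[A,X]\big)$$
is absolutely continuous with respect to Lebesgue measure.
\end{lemma}

\begin{proof}
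Let $S$ be a bounded interval with midpoint $E$. Let $Q\in\mathcal N$ be the projection onto the closure of the range of $1_S(A)P$. By polar decomposition, $Q$ is equivalent to a subprojection of $P$, so $\TR Q\le\TR P$. Since $Q\le1_S(A)$, we have
$$QP=Q1_S(A)P=1_S(A)P,\qquad\|(A-E)Q\|\le|S|/2.$$
It follows that $\nu(S)=\TR(Q[A,X])=\TR(Q[A-E,X]Q)$. Hence $|\nu(S)|\le\|X\|\,\TR(P)\,|S|$, and the distribution function of $\nu$ is Lipschitz.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:class}]
Take $h\in c$, viewed as an element of $F$. Write its centralizer as $\langle h_0\rangle$, with $h=h_0^u$ and $u\ge1$. Delete an edge $\mathsf e$ of the axis of $h$, and let $V^+$ be the side towards which $h$ translates. Put
$$\theta(w)=1_{V^+}(w^{-1}o),\qquad w\in F.$$
For $g\in F$, we have $\theta(gw)\ne\theta(w)$ exactly when $w\mathsf e$ lies on the path from $o$ to $g^{-1}o$. The action on edges is free, so this happens for finitely many $w$.

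Define a contraction $X$ on $\ell^2(F)$ by $X\delta_w=\theta(wh^{-1})\delta_{wh^{-1}}$. Then
$$[\lambda(g),X]\,\delta_w=\big(\theta(wh^{-1})-\theta(gwh^{-1})\big)\,\delta_{gwh^{-1}}.$$
This operator has finitely many nonzero entries, and
$$\Tr\,[\lambda(g),X]=\sum_{w\,:\,g=whw^{-1}}\big(\theta(wh^{-1})-\theta(w)\big).$$
The sum is empty if $g\notin c$. If $g=w_0hw_0^{-1}$, it runs over $w=w_0h_0^{-j}$ with $j\in\Z$. Setting $y=w_0^{-1}o$, it becomes
$$\sum_{j\in\Z}\big(1_{V^+}(h_0^{j+u}y)-1_{V^+}(h_0^jy)\big)=u,$$
because $h_0^jy$ lies in $V^+$ for $j\gg0$ and outside $V^+$ for $j\ll0$.

Let $L(B)$ be the group von Neumann algebra of $B$. Equip
$$\mathcal N=M_n(\C)\otimes L(B)\,\bar\otimes\,\mathcal B(\ell^2(F))$$
with the product trace $\TR$, using $\Tr$ on the outer factors and the canonical trace on $L(B)$. Regard $H$ and $X$ as elements of $\mathcal N$. We have shown that $\TR[a,X]=u\,\tau_c(a)$ for all $a\in M_n(\C\Gamma)$. We have also shown that Lemma \ref{lem:comm} applies to $H$ and $X$, with $P$ of finite rank in the last factor. Let $\nu$ be the resulting measure. The Leibniz rule gives
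$$u\,\tau_c(H^p)=\TR[H^p,X]=p\,\TR\big(H^{p-1}[H,X]\big)=p\int x^{p-1}d\nu(x),$$
and so
$$f_c(z)=-\frac1u\int\frac{d\nu(x)}{z-x}.$$
The measure $\nu$ vanishes on $\mu_H$-null sets by its definition, and on Lebesgue null sets by the lemma. Thus $\nu\ll\mu_H^{\ac}$, and $\nu$ is supported in $\Spec_{\ac}(H)$.
\end{proof}

\section{A Perturbation Determinant}\label{sec:det}

In this section we construct a generating function that sorts the $f_c$ by translation length.

\subsection{The Pytlik--Szwarc Representations}

Let $\pi_0$ be the permutation representation of $\Gamma$ on $\ell^2(V)$. For $x\in V$, define $P_x$ on finitely supported functions as follows: $P_x\delta_x=0$, and $P_x\delta_y=\delta_{y'}$ if $y\neq x$ and $y'$ is the neighbor of $y$ closest to $x$. This map is locally nilpotent, so $T_x=1-sP_x$ is invertible on finitely supported functions for every $s\in\C$. Put
$$\pi_s(g)=T_o^{-1}\pi_0(g)T_o=T_o^{-1}T_{go}\,\pi_0(g).$$
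The following properties go back to \cite{PS,Val}. We include the short verification.

\begin{lemma}\label{lem:PS}
Let $g\in\Gamma$ and $l=d(o,go)$.
\begin{enumerate}[i)]
\item The matrix $\pi_s(g)-\pi_0(g)$ has finitely many nonzero entries. They are polynomials in $s$ of degree at most $l+1$ that vanish at $0$. In particular, $\pi_s$ is a representation by bounded operators on $\ell^2(V)$.
\item If $|s|<1$, then $\|\pi_s(g)\|\le2/(1-|s|)$.
\item $\Tr(\pi_s(g)-\pi_0(g))$ equals $s^{\len(g)}$ if $\len(g)>0$, and equals $0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $o=x_0,\dots,x_l=go$ be the path from $o$ to $go$. The operator
$$T_o^{-1}T_{go}-1=sT_o^{-1}(P_o-P_{go})$$
has nonzero entries only on this path. Its $(x_i,x_j)$ entry is
\begin{equation}\label{eq:entries}
s^{j-i}\,1_{\{i<j\}}-s^{j-i+2}\,1_{\{i\le j+1\le l\}}.
\end{equation}
This proves i). For $|s|<1$, the absolute row and column sums of (\ref{eq:entries}) are at most $2|s|/(1-|s|)$, so Schur's test gives ii).

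Changing the root from $o$ to $o'$ conjugates $\pi_s$ by $W=T_o^{-1}T_{o'}$. Since $W-1$ has finite rank, $\Tr(W^{-1}AW-A)=\Tr(W^{-1}[A,W-1])=0$ for every bounded $A$. Hence the trace in iii) does not depend on the root. If $\len(g)=0$, take a root fixed by $g$, so that $\pi_s(g)=\pi_0(g)$. Otherwise take a root on the axis. Then $l=\len(g)$, and $x_0$ is the only vertex $x$ such that both $x$ and $gx$ lie on the path. The trace is therefore the $(x_0,x_l)$ entry of (\ref{eq:entries}), which is $s^l$.
\end{proof}

Choose $r\ge1$ such that $d(o,go)\le r$ whenever $H_g\ne0$. Define
$$\mathbf H_s=\sum_gH_g\otimes\pi_s(g)\otimes g,$$
and let $\lambda(\mathbf H_s)$ denote its action on $\C^n\otimes\ell^2(V)\otimes\ell^2(\Gamma)$. The point of the next lemma is that $s$ may leave the unit disk.

\begin{lemma}\label{lem:invert}
If $z\in\cD$ and $|s|\le e^{\gamma(z)/(2r)}$, then $z-\lambda(\mathbf H_s)$ is invertible.
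\end{lemma}

\begin{proof}
For $|s|<1$, the map $\xi\otimes\delta_g\mapsto\pi_s(g)\xi\otimes\delta_g$ intertwines $1\otimes\lambda$ with $\pi_s\otimes\lambda$. Both it and its inverse have norm at most $2/(1-|s|)$. Since $\|\mathsf C_p(\lambda(H))\|\le1$, we get
$$\|\mathsf C_p(\lambda(\mathbf H_s))\|\le4(1-|s|)^{-2}\qquad(|s|<1).$$
Every $g$ in the support of $\mathsf C_p(H)$ has $d(o,go)\le rp$. By Lemma \ref{lem:PS} i), $\mathsf C_p(\lambda(\mathbf H_s))$ is thus a polynomial in $s$ of degree at most $rp+1$. For $0<t<1$, the maximum principle outside the circle $|s|=t$ yields
$$\|\mathsf C_p(\lambda(\mathbf H_s))\|\le4(1-t)^{-2}\max(1,|s|/t)^{rp+1}\qquad\forall s\in\C.$$
If $z\in\cD$ lies in the spectrum of $\lambda(\mathbf H_s)$, this also bounds $|\mathsf C_p(z)|$. Taking $p$-th roots and letting $p\to\infty$, then $t\to1$, gives $\gamma(z)\le r\log\max(1,|s|)$. This contradicts the hypothesis on $s$.
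\end{proof}

\subsection{A Common Banach Algebra}

For $a\in\C\Gamma$ put
$$\|a\|_{\fB}=\Big\|\sum_g|a_g|\,\lambda(q(g))\Big\|_{\cred(\Gamma')}.$$
This is a submultiplicative norm, bounded by $\|a\|_1$. Let $\fB$ be the completion, and norm $M_m(\fB)$ by the largest row sum. Let $\sigma_k(g)=\rho_k(g)\otimes\lambda(q(g))$. The normalized character of $\sigma_k$ is
$$\chi_k(g)=d_k^{-1}\Tr\rho_k(g)\cdot1_{\ker q}(g).$$
We fix a finite generating set of $\Gamma$ containing the support of $H$, and use its image to generate $\Gamma'$.

\begin{lemma}\label{lem:B}
The algebra $\fB$ has the following properties.
\begin{enumerate}[i)]
\item The representations $\lambda$ and $\sigma_k$ extend to contractive homomorphisms on $\fB$. For $a\in M_m(\fB)$ we have $\|\sigma_k(a)\|\to\|\lambda(a)\|$.
\item The traces $\tau_c$ with $c\subset\ker q$ extend to $M_m(\fB)$, and $\sum_{c\subset\ker q}|\tau_c(a)|\le m\|a\|_{\fB}$.
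\item If $q$ is injective on the support of $a\in\C\Gamma$, then $\|a\|_{\fB}\le C\big(\sum_g(1+|g|)^{2\alpha}|a_g|^2\big)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho$ be a unitary representation of $F$, and let $\xi$ be a square summable function on $\Gamma'$ with values in its Hilbert space. Then
$$\Big\|\sum_ga_g\,\rho(g)\,\xi\big(q(g)^{-1}x\big)\Big\|\le\sum_g|a_g|\,\big\|\xi\big(q(g)^{-1}x\big)\big\|\qquad\forall x\in\Gamma'.$$
So $\rho\otimes(\lambda\circ q)$ is contractive for $\|\cdot\|_{\fB}$. If $\rho$ is the regular representation of $F$, this tensor product is a multiple of the regular representation of $\Gamma$, by Fell's principle. The convergence in i) holds on $M_m(\C\Gamma)$ by Proposition \ref{prop:exact} with $\mathcal A=M_m(\cred(\Gamma'))$. It extends to $M_m(\fB)$ by density.

For ii), note that $\sum_{g\in\ker q}|a_g|$ is the coefficient at $e$ of the operator that defines $\|a\|_{\fB}$. Part iii) follows from the rapid decay of $\Gamma'$, since $|q(g)|\le|g|$.
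\end{proof}

\subsection{The Determinant and its Coefficients}

Choose a finite set $\Omega\subset V$ such that $\pi_s(g)-\pi_0(g)$ is supported on $\Omega\times\Omega$ for all $s$, whenever $H_g\ne0$. Put $m=n|\Omega|$. Then
$$K(s)=\mathbf H_s-\mathbf H_0$$
can be regarded as a polynomial in $s$ with values in $M_m(\C\Gamma)$, and $K(0)=0$. Let $G(z)=(z-\lambda(H))^{-1}$. Define a block matrix $R(z)$ by
\begin{equation}\label{eq:R}
R(z)_{xy}=\sum_{g\,:\,gy=x}G(z)_g\otimes g,\qquad x,y\in\Omega.
\end{equation}

\begin{lemma}\label{lem:R}
Formula (\ref{eq:R}) defines a holomorphic function $R:\cD\to M_m(\fB)$. There is an integer $\beta\ge1$ such that, for every $M>0$,
$$\|R(z)\|_{\fB}\le C_M|\im z|^{-\beta}\qquad(|z|\le M,\ z\notin\R).$$
\end{lemma}

\begin{proof}
Let $z\in\cD$ with $|z|\le M$. Put $\eta=\operatorname{dist}(z,[-1,1])$ and $A=(M+1)^2$. For $j\ge0$, the expression
$$\frac{\bar z-x}{A}\sum_{0\le i<j}\Big(1-\frac{|z-x|^2}{A}\Big)^i$$
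is a polynomial in $x\in\R$ of degree less than $2j$. On $[-1,1]$ it differs from $(z-x)^{-1}$ by at most $\eta^{-1}e^{-j\eta^2/A}$. Its value at $H$ is supported on $\{|g|<2j\}$. Hence
$$\sum_{|g|\ge2j}\|G(z)_g\|^2\le n\,\eta^{-2}e^{-2j\eta^2/A}.$$
Summing over $j$, we see that $\sum_g(1+|g|)^{2\alpha}\|G(z)_g\|^2$ converges locally uniformly on $\cD$ and is at most $C_M\eta^{-4\alpha-4}$.

The set $\{g:gy=x\}$ is empty or is a coset of the stabilizer of $y$, so $q$ is injective on it. By Lemma \ref{lem:B} iii), the partial sums of (\ref{eq:R}) over balls converge locally uniformly in $M_m(\fB)$. The bound follows with $\beta=\lceil2\alpha+2\rceil$, since $\eta\ge|\im z|$.
\end{proof}

For $z\in\cD$, define $D(s,z)\in M_m(\fB)$ and coefficients $Y_j(z)$ by
$$D(s,z)=1-K(s)R(z),\qquad\log D(s,z)=\sum_{j\ge1}Y_j(z)s^j\quad\text{for small }s.$$
Each $Y_j$ is a polynomial in $R(z)$ and the coefficients of $K$, so it is holomorphic on $\cD$.

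\begin{proposition}\label{prop:det}
The following hold for $z\in\cD$.
\begin{enumerate}[i)]
\item If $|s|\le e^{\gamma(z)/(2r)}$, then $\lambda(D(s,z))$ is invertible.
\item For a class $c\subset\ker q$, the value $\tau_c(Y_j(z))$ equals $f_c(z)$ if $\len(c)=j$, and equals $0$ otherwise.
\item For every $M>0$ there is $C_0$ such that, for all $j\ge1$ and all nonreal $z$ with $|z|\le M$,
$$\sum_{c\subset\ker q,\ \len(c)=j}|f_c(z)|\le\big(C_0|\im z|^{-\beta}\big)^j.$$
\end{enumerate}
\end{proposition}

\begin{proof}
i) For large $|z|$, the Neumann series shows that $R(z)$ is the $\Omega\times\Omega$ corner of $(z-\mathbf H_0)^{-1}$. By analytic continuation, $\lambda(R(z))$ is the corner of $(z-\lambda(\mathbf H_0))^{-1}$ for all $z\in\cD$. Consider
$$(z-\lambda(\mathbf H_s))(z-\lambda(\mathbf H_0))^{-1}=1-\lambda(K(s))(z-\lambda(\mathbf H_0))^{-1}.$$
The right side is block triangular for the decomposition $V=\Omega\sqcup(V\setminus\Omega)$, with diagonal blocks $\lambda(D(s,z))$ and $1$. The left side is invertible by Lemma \ref{lem:invert}.

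ii) By analytic continuation, we may take $|z|$ large. We work with $|s|\le1$ in the convolution algebra of $\ell^1$ functions on $\Gamma$ with values in $\mathcal B(\C^n\otimes\ell^2(V))$. There all the series below converge. The functional $\tau_c$ is defined on the ideal of $\ell^1$ functions with trace class values, and $\tau_c(ab)=\tau_c(ba)$ whenever one factor is in this ideal. The two functions of $t\in[0,1]$
$$\tau_c\log\big(1-tK(s)R(z)\big),\qquad\tau_c\Big(\log\Big(1-\frac{\mathbf H_0+tK(s)}z\Big)-\log\Big(1-\frac{\mathbf H_0}z\Big)\Big)$$
vanish at $0$ and have the same derivative $-\tau_c\big(K(s)(z-\mathbf H_0-tK(s))^{-1}\big)$. Therefore
$$\tau_c\log D(s,z)=-\sum_{p\ge1}\frac{\tau_c(\mathbf H_s^p-\mathbf H_0^p)}{p\,z^p}
=-\sum_{p\ge1}\frac1{p\,z^p}\sum_{g\in c}\Tr\,(H^p)_g\cdot\Tr\big(\pi_s(g)-\pi_0(g)\big).$$
By Lemma \ref{lem:PS} iii), this is $s^{\len(c)}f_c(z)$ if $c$ is nontrivial, and $0$ if $c=\{e\}$.

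iii) We have $\|K(s)\|_{\fB}\le C|s|$ for $|s|\le1$. By Lemma \ref{lem:R} there is $c_M>0$ such that $\|K(s)R(z)\|_{\fB}\le1/2$ whenever $|s|\le c_M|\im z|^\beta$. On this disk $\|\log D(s,z)\|_{\fB}\le1$. Cauchy's estimate gives $\|Y_j(z)\|_{\fB}\le(c_M|\im z|^\beta)^{-j}$. Now apply ii) and Lemma \ref{lem:B} ii), with $C_0=m/c_M$.
\end{proof}

\section{Proof of Theorem \ref{thm:compare}}\label{sec:compare}

By compactness of $J$, it suffices to treat a neighborhood of one point $E_0\in I$. Choose $\delta>0$ with $[E_0-2\delta,E_0+2\delta]\subset I$. Write $\Delta_t$ for the open disk of radius $t$ about $E_0$. Fix $M>\|H\|_1+|E_0|+2\delta$, and take $C_0$ from Proposition \ref{prop:det} iii). For $z\in\cD$ define
\begin{equation}\label{eq:L}
L_{k,j}(z)=\sum_{c\subset\ker q,\ \len(c)=j}\chi_k(c)f_c(z)=\sum_{c\subset\ker q}\chi_k(c)\,\tau_c(Y_j(z)).
\end{equation}
This is a bounded linear functional of $Y_j(z)$, so it is holomorphic on $\cD$. Since $|\chi_k|\le1$,
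\begin{equation}\label{eq:crude}
|L_{k,j}(z)|\le\big(C_0|\im z|^{-\beta}\big)^j\qquad(|z|\le M,\ z\notin\R).
\end{equation}
The same bound holds for every partial sum of the first series in (\ref{eq:L}). It is important that $C_0$ does not depend on $k$.

\bigskip
\noindent\emph{Step 1: Continuation across $I$.} Fix $k$ and $j$. The open interval $I$ does not meet $\Spec_{\ac}(H)$. By Proposition \ref{prop:class}, the finite partial sums are holomorphic near $\overline{\Delta_{2\delta}}$. Let $a,b$ be the real points of $\partial\Delta_{2\delta}$. On this circle,
$$|z-a|\,|z-b|=4\delta\,|\im z|.$$
After multiplication by $((z-a)(z-b))^{\beta j}$, the partial sums are therefore uniformly bounded on the circle, and hence in the disk. They converge off the real axis. By Vitali's theorem, $L_{k,j}$ extends holomorphically to $\Delta_{2\delta}$.

\bigskip
\noindent\emph{Step 2: Decay away from the real axis.} For $0<\epsilon<\delta/4$ put
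$$Z_\epsilon=\{z:|z|\le M,\ |\im z|\ge\epsilon\}.$$
We claim that there is $k_0(\epsilon)$ such that, for each $k\ge k_0(\epsilon)$, there is $A_k\ge1$ with
\begin{equation}\label{eq:decay}
|L_{k,j}(z)|\le A_k\,e^{-j\gamma(z)/(2r)}\qquad(z\in Z_\epsilon,\ j\ge1).
\end{equation}

The set $\mathcal S=\{(s,z):z\in Z_\epsilon,\ |s|\le e^{\gamma(z)/(2r)}\}$ is compact. At each of its points, $\lambda(D)$ is invertible in $M_m(\cred(\Gamma))$, by Proposition \ref{prop:det} i). So there is $W\in M_m(\C\Gamma)$ with
$$\|\lambda(WD-1)\|<1/4,\qquad\|\lambda(DW-1)\|<1/4.$$
By Lemma \ref{lem:B} i), the same inequalities hold for $\sigma_k$ when $k$ is large. The function $D$ is continuous with values in $M_m(\fB)$, and the $\sigma_k$ are uniformly bounded there. The inequalities therefore persist, with $1/2$ in place of $1/4$, on a neighborhood that does not depend on $k$. By compactness, $\sigma_k(D)$ is invertible on all of $\mathcal S$ for $k\ge k_0(\epsilon)$.

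Fix such a $k$. Let $\operatorname{tr}_k$ be the trace on $M_m(\C)\otimes M_{d_k}(\C)\otimes\cred(\Gamma')$ that is unnormalized on the first factor and normalized on the other two. Then $\operatorname{tr}_k\circ\,\sigma_k=\sum_{c\subset\ker q}\chi_k(c)\tau_c$ on $M_m(\fB)$. The function
$$\operatorname{tr}_k\big(\sigma_k(D(s,z))^{-1}\,\sigma_k(\partial_sD(s,z))\big)$$
is continuous, hence bounded, on $\mathcal S$. It is holomorphic in $s$, and for small $s$ it equals
$$\partial_s\operatorname{tr}_k\sigma_k(\log D(s,z))=\sum_{j\ge1}j\,L_{k,j}(z)\,s^{j-1}.$$
Cauchy's estimate on the circle $|s|=e^{\gamma(z)/(2r)}$ proves (\ref{eq:decay}).

\bigskip
\noindent\emph{Step 3: Decay across the real axis.} On the circle $\partial\Delta_\delta$ define
$$\varphi_\epsilon(z)=\begin{cases}-\gamma(z)/(2r),&|\im z|\ge\epsilon,\\[2pt]\log\big(C_0|\im z|^{-\beta}\big),&0<|\im z|<\epsilon.\end{cases}$$
The logarithm is integrable on the circle, so $\varphi_\epsilon\to-\gamma/(2r)$ in $L^1$ as $\epsilon\to0$. The limit is negative almost everywhere. At points of $\Delta_{\delta/2}$, the normalized Poisson kernel of $\Delta_\delta$ lies between $1/3$ and $3$. We can thus fix $\epsilon\in(0,\delta/4)$ and $\kappa>0$ such that the Poisson integral of $\varphi_\epsilon$ is at most $-\kappa$ on $\Delta_{\delta/2}$. This choice does not involve $k$.

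Now let $k\ge k_0(\epsilon)$. By (\ref{eq:crude}) and (\ref{eq:decay}),
$$\log|L_{k,j}|\le\log A_k+j\varphi_\epsilon\qquad\text{almost everywhere on }\partial\Delta_\delta.$$
By Step 1, the left side is subharmonic near $\overline{\Delta_\delta}$, or identically $-\infty$. Consequently
\begin{equation}\label{eq:inside}
|L_{k,j}(z)|\le A_ke^{-\kappa j}\qquad(z\in\Delta_{\delta/2},\ j\ge1).
\end{equation}

\bigskip
\noindent\emph{Step 4: Summation.} By (\ref{eq:decay}) and (\ref{eq:inside}), the series $\Phi=\sum_{j\ge1}L_{k,j}$ defines a holomorphic function on $U=\operatorname{int}(Z_\epsilon)\cup\Delta_{\delta/2}$. For $z\in U$ with $|z|>\|H\|_1$, the expansions (\ref{eq:fc}) and (\ref{eq:L}) converge absolutely, jointly in all indices. The moments of the two operators satisfy
$$n\int x^p\,d(\mu_{H^{(k)}}-\mu_H)=\sum_{\{e\}\ne c\subset\ker q}\chi_k(c)\,\tau_c(H^p).$$
For these $z$, integration by parts gives
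$$\Phi(z)=n\int\log\Big(1-\frac xz\Big)\,d(\mu_{H^{(k)}}-\mu_H)(x)=n\int_\R\frac{N_{H^{(k)}}(x)-N_H(x)}{z-x}\,dx.$$
The intersection of $U$ with either open half-plane is connected and contains such points. So the identity between the outer expressions holds on $U\setminus\R$.

Thus the Cauchy transform of the bounded, compactly supported function $N_{H^{(k)}}-N_H$ extends holomorphically to $\Delta_{\delta/2}$. By Stieltjes inversion, this function vanishes almost everywhere on $(E_0-\delta/2,E_0+\delta/2)$. It is right continuous, so it vanishes everywhere on that interval. \qed

\section{Band Structure}\label{sec:bands}

\begin{proof}[Proof of Theorem \ref{thm:label}]
We may assume that $I=(a,b)$ is bounded. We induct on the number of free products in an expression for $\Gamma$, proving the statement for all periods at once.

If there are none, then $\Gamma=\Z^l$, and the case $l=0$ is trivial. For $l\ge1$, the Fourier transform turns $H$ into a Hermitian matrix of trigonometric polynomials on the torus. Its ordered eigenvalues $E_1\le\dots\le E_n$ are Lipschitz functions, and $n\mu_H$ is the sum of their laws under Haar measure. By the coarea formula, the set $\{\nabla E_i\ne0\}$ contributes an absolutely continuous measure to the law of $E_i$. Since $\mu_H^{\ac}(I)=0$, we get $\nabla E_i=0$ almost everywhere on $E_i^{-1}(I)$. The Lipschitz function $\min(b,\max(a,E_i))$ then has zero gradient almost everywhere, so it is constant. For $E\in I$, each set $\{E_i\le E\}$ is therefore empty or the whole torus. Hence $nN_H(E)\in\Z$.

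Otherwise $\Gamma=B\times(\Lambda_1*\Lambda_2)$ with $B,\Lambda_1,\Lambda_2\in\cP$, and $\Gamma'=B\times\Lambda_1\times\Lambda_2$ has an expression with one free product fewer. The group $\Gamma'$ is exact and has rapid decay. Apply Theorem \ref{thm:compare} to the representations $\rho_d$ of $\Lambda_1*\Lambda_2$ given by Lemma \ref{lem:models}.

Let $E\in I$, and let $J\subset I$ be a compact interval with $E$ in its interior. For all large $d$ we have $N_{H^{(d)}}=N_H$ on $J$. In particular, $\mu_{H^{(d)}}$ has no absolutely continuous part on the interior of $J$. The operator $H^{(d)}$ has period $nd$ on $\Gamma'$, so the induction hypothesis gives
$$nd\,N_H(E)=nd\,N_{H^{(d)}}(E)\in\Z\qquad\text{for all large }d.$$
Subtracting the statements for $d+1$ and $d$ gives $nN_H(E)\in\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Gamma_0\le\Gamma$ be the given subgroup. A choice of coset representatives identifies $H$ with a periodic operator of period $\iota n$ on $\Gamma_0$ with the same density of states. Embedding $\Gamma_0$ in a larger group does not change the moments. So we may assume that $\Gamma\in\cP$, and we rename $\iota n$ as $n$.

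The function $N_H$ takes different values on different components of $\R\setminus\Spec(H)$. By Theorem \ref{thm:label}, these values lie in $\{0,1/n,\dots,1\}$. Hence $\Spec(H)$ has at most $n$ components. Those that are points are isolated, and do not belong to $\Spec_{\ac}(H)$.

Let $E$ lie in a component of positive length, and suppose that $E\notin\Spec_{\ac}(H)$. Then $\mu_H^{\ac}(I)=0$ for some open interval $I\ni E$. By Theorem \ref{thm:label}, the monotone function $N_H$ takes finitely many values on $I$. So $\Spec(H)\cap I$ is finite, which is a contradiction.
\end{proof}

Corollary \ref{cor:trees} is the case $\Gamma=\pi_1(\cG_1)\times\dots\times\pi_1(\cG_k)$ and $n=\prod_i|V(\cG_i)|$. In Corollary \ref{cor:cayley} we have $\iota=n=1$, so the spectrum is connected. It is not a point, because $H$ is not a scalar.

\section{Future Research}\label{sec:future}

\paragraph{Embedded Singular Spectrum.} Our argument needs an interval across which every $f_c$ is holomorphic. It says nothing about the singular part of $\mu_H$ where absolutely continuous spectrum is present. We expect that the picture on a single tree persists.

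\begin{conjecture}
A periodic operator on a group in $\cP$ has no singular continuous spectrum, and $d\mu_H^{\ac}/dx$ is positive almost everywhere on its spectrum.
\end{conjecture}

\paragraph{Other Amalgams.} The group $B\times(\Lambda_1*\Lambda_2)$ is the free product of $B\times\Lambda_1$ and $B\times\Lambda_2$ with amalgamation over $B$. Proposition \ref{prop:class} uses that the elements of $\ker q$ commute with $B$, which is what places $X$ in the semifinite algebra $\mathcal N$. This fails for general amalgamated free products.

\begin{problem}
Extend Theorem \ref{thm:label} to all right-angled Artin groups, and to torsion-free irreducible cocompact lattices in products of trees.
\end{problem}

\end{document}
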